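\documentclass[12pt,reqno]{amsart}

\title{Irreducible symplectic varieties from singularities of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm,amssymb,enumerate,longtable,array}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem{remark}[subsubsection]{Remark}

\def\lto{\longrightarrow}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\cJ{\mathcal J}
\DeclareMathOperator{\Res}{Res}
\newcommand{\step}{\par\noindent\refstepcounter{subsubsection}(\thesubsubsection)\ }

\begin{document}

\begin{abstract}
We attach to every weighted homogeneous isolated singularity of K3 type a
$\Q$-factorial terminal irreducible symplectic variety with simply connected
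regular locus, and we read off its dimension and its second Betti number from
the Milnor algebra. Reid's 95 families of K3 surfaces yield in this way at
least 89 deformation types, of dimensions between 60 and 480.
\end{abstract}

\maketitle
\parskip 5pt

\section*{Introduction}

O'Grady \cite{OG} recognized his ten dimensional symplectic manifold as a new
one by its second Betti number. His argument goes through the divisor of
non-locally-free sheaves, whose fibers over the Donaldson--Uhlenbeck space were
later determined by Nagai \cite{N}. Behind both works lies the problem of
finding irreducible symplectic varieties and telling them apart. Among manifolds
there may be nothing left to find: Engel and Marquand \cite{JS} announce that
the known list is complete for $b_2\geqslant 5$. The singular varieties, which
are the symplectic factors of the decomposition theorem \cite{HP}, are much less
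understood. Examples come from moduli of sheaves \cite{PR}, from
terminalizations of finite quotients \cite{Me,BGMM,C}, and from relative Prym
varieties \cite{BCG}. Liu, Liu and Xu \cite{LLX} found one more, of dimension 42
and with $b_2\geqslant 24$, by compactifying the intermediate Jacobians of the
cubic fivefolds through a fixed cubic fourfold.

In this article we give a general construction, of which that last example is a
single instance. The input is a weighted homogeneous polynomial $f$ of degree
$d$ with an isolated critical point, such that the socle of the Milnor algebra
$Q$ has degree $2d$. The output (Theorem \ref{main}) is a $\Q$-factorial
terminal irreducible symplectic variety $X_f$ with
\[
\dim X_f=\dim Q-\dim Q_d-2,\qquad b_2(X_f)=\dim Q_d+4 .
\]
Its regular locus is simply connected, so it is not a quasi-\'etale quotient of
another variety. The equations of Reid's 95 families of K3 surfaces are such
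polynomials. They give at least 89 deformation types, and together with the
cubic fourfold they realize every value $5\leqslant b_2\leqslant 24$ other than
19 (Corollary \ref{cor}).

The variety $X_f$ compactifies the intermediate Jacobians of the deformations of
$f$ of negative weight, in the sense of Pinkham \cite{P}. That intermediate
Jacobians of varieties through a fixed divisor can form an integrable system is
an idea of Donagi and Markman \cite{DM}. It was developed for smooth Fano
threefolds and cubic fivefolds in \cite{IM1,Mar,IM2}, and period maps of
singularities were related to symplectic structures in \cite{VG}. To compactify
we use a theorem of Sacc\`a \cite{Sac}, as is done in \cite{LLX}, where its
application to smooth Fano threefolds is also suggested.

Sacc\`a's theorem needs a form that extends to a compactification and stays
non-degenerate over the discriminant. For cubics this is obtained from algebraic
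cycles and the geometry of nodal cubics \cite{LSV,LLX}. We use instead the
Milnor lattice (\S 2). The cohomology of the Gauss--Manin system along one
general line is as small as it can be, and this yields both the non-degeneracy
of the form and the exact value of $b_2$. The invariants of $X_f$ are calculated
in \S 3. The method has limits: every $X_f$ is singular, and we do not answer
the question whether $b_2>24$ is possible (\cite{JS}, Problem 20).

\section{The intermediate Jacobian fibration}

We work over $\C$. A normal projective variety is \emph{symplectic} if its
regular locus carries a symplectic form that extends to a resolution. It is
\emph{irreducible symplectic} if, on every finite quasi-\'etale cover, this form
generates the algebra of reflexive forms.

Give the variables $x_1,\dots,x_k$ positive integral weights $q_1,\dots,q_k$
with no common factor, and let $\mathfrak m=(x_1,\dots,x_k)$. Let
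$f\in\mathfrak m^3$ be weighted homogeneous of degree $d$, with no critical
point other than the origin. Its Milnor algebra
\[
Q=\C[x_1,\dots,x_k]/(\partial f/\partial x_1,\dots,\partial f/\partial x_k)
=\bigoplus_j Q_j
\]
is a graded Gorenstein algebra of dimension $\mu=\prod_i(d/q_i-1)$, with socle
in degree $\sum_i(d-2q_i)$. We say that $f$ is \emph{of K3 type} if
\begin{equation}\label{K3type}
\sum_{i=1}^k(d-2q_i)=2d,
\end{equation}
and we assume this from now on. Since the $x_i$-axis is not critical, $f$
contains a monomial $x_i^rx_j$ with $r\geqslant 2$. Hence $q_i<d/2$ for all $i$.
Also \eqref{K3type} forces $k\geqslant 3$.

If $k$ is even, put $g=f$. If $k$ is odd, then $d$ is even, and we put
$g=f+x_{k+1}^2$ with $q_{k+1}=d/2$. Thus $g$ has an even number $m=2p\geqslant4$
of variables, its Milnor algebra is $Q$, and $q_1+\dots+q_m=(p-1)d$. Choose a
monomial basis $\varphi_0,\dots,\varphi_n$ of $\bigoplus_{j<d}Q_j$ with
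$\varphi_0=1$ and $\varphi_i=x_i$ for $1\leqslant i\leqslant k$. Let
\[
G(x,s)=g(x)+\sum_{j=0}^n s_j\varphi_j(x),\qquad s\in A=\C^{n+1}.
\]
This is homogeneous of degree $d$ if $s_j$ has weight $a_j=d-\deg\varphi_j>0$.
We let $\C^*$ act on $x$ and $s$ with these weights, and put
\[
B=(A\setminus 0)/\C^*=\PP(a_0,\dots,a_n).
\]
As $Q_j$ is dual to $Q_{2d-j}$, we have
\begin{equation}\label{mu}
\mu=2n+t,\qquad\text{where } t=\dim Q_d+2 .
\end{equation}

Let $Y_s=\{G(\cdot,s)=0\}\subset\C^m$. Its closure $\overline Y_s$ in
$\PP(1,q_1,\dots,q_m)$ is defined by
$\overline G=g+\sum s_jx_0^{a_j}\varphi_j$, and its divisor at infinity
\[
Z=\{g=0\}\subset\PP(q_1,\dots,q_m)
\]
is quasi-smooth and independent of $s$. Let $D\subset A$ be the locus where
$Y_s$ is singular, and let $\Delta\subset B$ be its image. For $s\notin D$ the
hypersurface $\overline Y_s$ is quasi-smooth. Put
\[
\begin{gathered}
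V_s=H^{m-1}(\overline Y_s,\Q)(p-1),\qquad H_s=H^{m-1}(Y_s,\Q)(p-1),\\
T=H^{m-2}_{prim}(Z,\Q)(p-2).
\end{gathered}
\]
The Gysin sequence is an exact sequence of mixed Hodge structures
\begin{equation}\label{gysin}
0\lto V_s\lto H_s\lto T\lto 0 .
\end{equation}
By the theorem of Griffiths and Steenbrink \cite{St}, the residue map identifies
\[
H^{m-2-j,j}_{prim}(Z)\cong Q_{(j+2-p)d},\qquad
H^{m-1-j,j}(\overline Y_s)\cong R_{(j+2-p)d-1},
\]
where $R$ is the Jacobian ring of $\overline G$. Therefore $T$ has weight two
and Hodge numbers $(1,t-2,1)$, while $V_s$ is of type $(1,0)+(0,1)$ with
\begin{equation}\label{E}
E_s:=V_s^{1,0}\cong R_{d-1}.
\end{equation}
As $Y_s$ is diffeomorphic to the Milnor fiber of $g$, we have $\dim H_s=\mu$,
so that $\dim V_s=2n$ by \eqref{mu}.

Let $\Lambda_s$ be the image of $H_{m-1}(Y_s,\Z)$ in
$H_{m-1}(\overline Y_s,\Q)$. It is a lattice of rank $2n$, and the intersection
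form makes the intermediate Jacobian $E_s^\vee/\Lambda_s$ a polarized abelian
variety of dimension $n$. These form a $\C^*$-equivariant projective abelian
scheme over $A\setminus D$. Let $A^0\subset A$ be the open set on which $\C^*$
acts freely. The abelian scheme descends to
\[
J\lto U=(A^0\setminus D)/\C^*\subset B .
\]

\begin{theorem}\label{main}
Let $f$ be of K3 type. There is a projective irreducible symplectic variety
$X_f$ of dimension $2n=\mu-t$, with $\Q$-factorial terminal singularities, that
has the following properties.
\begin{enumerate}[\rm(i)]
\item There is a Lagrangian fibration $\pi:X_f\to B=\PP(a_0,\dots,a_n)$ with
$\pi^{-1}(U)=J$.
\item $H^2(X_f,\Q)\cong T\oplus\Q(-1)^{\oplus2}$ as Hodge structures. In
particular, $b_2(X_f)=\dim Q_d+4$.
\item The regular locus of $X_f$ is simply connected.
\item $X_f$ is singular and has no projective symplectic resolution.
\end{enumerate}
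\end{theorem}

When $f$ is a cubic in six variables, $B=\PP(1^{15},2^6,3)$ and we are in the
situation of \cite{LLX}; the theorem gives $b_2=24$. When $m=4$, the divisor $Z$
is a K3 surface with Du Val singularities.

\begin{corollary}\label{cor}
The varieties $X_f$ attached to Reid's 95 families take 89 different values of
$(\dim,b_2)$, so they belong to at least 89 locally trivial deformation classes.
Their dimensions lie between 60 and 480, and their second Betti numbers are the
integers from 5 to 23 other than 19.
\end{corollary}

The proofs of the theorem and the corollary occupy \S 2 and \S 3.

\begin{remark}
The value $b_2=19$ is attained by an example of Carini \cite{C}. Hence every
integer from 5 to 24 is the second Betti number of a $\Q$-factorial terminal
irreducible symplectic variety.
\end{remark}

\begin{remark}
The irreducible symplectic varieties obtained as moduli spaces of sheaves on a
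K3 or an abelian surface, for a generic polarization, have $b_2=23$ or $7$
\cite{PR}. Of our 89 pairs $(\dim,b_2)$, 81 have $b_2\neq 7,23$. All 89 differ
in dimension from O'Grady's manifolds, from the examples of \cite{C,LLX}, and
from the known fourfolds. We have not compared them with relative Prym varieties
or with terminalizations of quotients of large dimension.
\end{remark}

\section{Hodge theoretic description of the symplectic form}

This section produces the data needed to compactify $J$.

\begin{theorem}\label{form}
There is a smooth open set $B_1\supset U$ of $B$, with complement of codimension
at least two, over which $J$ extends to a smooth quasi-projective group scheme
$\cJ\to B_1$ with connected fibers. The variety $\cJ$ carries a symplectic form
$\sigma$ that vanishes on the fibers and extends to every smooth
compactification of $\cJ$.
\end{theorem}

By a \emph{general line} we mean a line $\ell\subset A$ on which $s_0$ varies
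and $s_1,\dots,s_n$ take general constant values. We write
$\ell^\circ=\ell\setminus D$.

\begin{proposition}\label{top}
With this notation, the following hold.
\begin{enumerate}[\rm(i)]
\item $A\setminus A^0$ has codimension at least two.
\item $D$ is an irreducible hypersurface. A general line meets it transversally
in $\mu$ points $c_1,\dots,c_\mu$, at each of which $Y_s$ has a single node. The
map $\pi_1(\ell^\circ)\to\pi_1(U)$ is surjective.
\item $H_{m-1}(Y_s,\Z)$ is generated by vanishing cycles $\delta$, which form a
single monodromy orbit up to sign. The local monodromies are
$\gamma\mapsto\gamma\pm\langle\gamma,\delta\rangle\delta$. For every vanishing
cycle $\delta$ there is a cycle $\delta'$ with
$\langle\delta',\delta\rangle=1$.
\item The monodromy representation on $V_s\otimes\C$ is irreducible. The
coinvariants of $\Lambda_s$ and the invariants of $H_s$ are zero.
\end{enumerate}
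\end{proposition}

\begin{proof}
(i) We must show that for each prime $e$, at least two of the $a_j$ are prime to
$e$. Suppose that at most one is.

Assume first $e\nmid d$. The exception is then $a_0=d$, so every degree $j$ with
$0<j<d$ and $Q_j\neq0$ is congruent to $d$ modulo $e$. This applies to
$q_1,\dots,q_k$. The Jacobian ideal of $f$ has an image of dimension at most $k$
in $\mathfrak m^2/\mathfrak m^3$, so some $x_ix_j$ is non-zero in $Q$. Its
degree is less than $d$. Hence $2d\equiv d$, a contradiction.

Assume next $e\mid d$. Then at most one $\varphi_j$ has degree prime to $e$.
Since the weights have no common factor, it is a variable, say $x_1$. By
\eqref{K3type} we get $e\mid 2q_1$, so $e=2$. The monomials $x_1x_2$ and
$x_1x_3$ have odd degrees strictly between $q_1$ and $d$, so they vanish in $Q$.
But $\partial f/\partial x_1$ is the only partial derivative of odd degree, so
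the odd part of the image of the Jacobian ideal in
$\mathfrak m^2/\mathfrak m^3$ has dimension at most one. This is again a
contradiction.

(ii) The ring $\C[x,s]/(\partial_xG)$ is free of rank $\mu$ over $\C[s]$. The
determinant of multiplication by $G$ on it defines $D$, and is monic of degree
$\mu$ in $s_0$. The equations $G=\partial_xG=0$ can be solved for
$s_0,\dots,s_k$ (and give $x_{k+1}=0$ if $k$ is odd). Their zero set is thus an
affine space, and its image $D$ is irreducible.

For general $s_1,\dots,s_k$ the critical points of $G(\cdot,s)$ are
non-degenerate, by Sard's theorem. The gradient of a critical value with respect
to $(s_1,\dots,s_k)$ is the corresponding critical point, so the $\mu$ critical
values are distinct in general. This proves the second assertion. Since the
equation of $D$ is monic in $s_0$, Zariski's theorem shows that
$\pi_1(\ell^\circ)$ surjects onto $\pi_1(A\setminus D)$. By (i), $\ell$ lies in
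$A^0$, and $\pi_1(A\setminus D)=\pi_1(A^0\setminus D)$ surjects onto $\pi_1(U)$.

(iii) After scaling by $\C^*$, the line $\ell$ parametrizes the level sets of a
morsification of $g$. The assertions are then classical Picard--Lefschetz theory
(\cite{AGV}, Part I). For the last one, note that a degenerate critical point
deforms to one of type $A_2$, which supplies two vanishing cycles with
intersection number $\pm1$.

(iv) The intersection form on $\Lambda_s\otimes\C$ is non-degenerate. So a
non-zero invariant subspace contains some vanishing cycle, and hence all of
them. The monodromy attached to $\delta$ moves $\delta'$ by $\pm\delta$. Thus
the coinvariants of $H_{m-1}(Y_s,\Z)$ vanish, which implies the remaining two
assertions.
\end{proof}

The sequences \eqref{gysin} descend to an exact sequence $0\to V\to H\to T\to0$
of variations of mixed Hodge structure on $U$. The quotient $T$ is constant,
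because $\C^*$ acts trivially on $Z$. We write $E\subset V\otimes\mathcal O_U$
for the Hodge bundle, $\nabla$ for the Gauss--Manin connection, and
\[
\partial:T\lto H^1(U,V)
\]
for the connecting homomorphism. The class
\[
\omega_s=\Res_{Y_s}\frac{dx_1\wedge\dots\wedge dx_m}{G^{p-1}}
\]
is $\C^*$-invariant, as $\sum q_i=(p-1)d$. It defines a holomorphic section
$\omega$ of $H\otimes\mathcal O_U$. On $A\setminus D$ we put
\begin{equation}\label{eta}
\eta_j=\nabla_{\partial/\partial s_j}\omega
=-(p-1)\Res_{Y_s}\frac{\varphi_j\,dx_1\wedge\dots\wedge dx_m}{G^{p}} .
\end{equation}

\begin{proposition}\label{period}
The image of $\omega_s$ in $T\otimes\C$ is a generator $\tau$ of $T^{2,0}$ that
does not depend on $s$. The closed form $\nabla\omega$ takes values in $E$,
represents $\partial\tau$ up to sign, and defines an isomorphism from the
tangent bundle of $U$ to $E$.
\end{proposition}

\begin{proof}
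Let $\Omega$ be the contraction of $dx_0\wedge\dots\wedge dx_m$ with the Euler
field. The form defining $\omega_s$ is $\Omega/(x_0\overline G^{\,p-1})$. It has
a simple pole along $x_0=0$, with residue $\pm\Omega'/g^{p-1}$, where $\Omega'$
is the analogous form on $\PP(q_1,\dots,q_m)$. Thus $\tau$ corresponds to a
generator of $Q_0$. As $\omega$ lifts the flat section $\tau$, the form
$\nabla\omega$ has values in $V\otimes\mathcal O_U$ and represents
$\pm\partial\tau$.

The form in \eqref{eta} is $x_0^{a_j-1}\varphi_j\Omega/\overline G^{\,p}$, which
has no pole along $x_0=0$. So $\eta_j$ lies in $E_s$, and under \eqref{E} it is
a non-zero multiple of the class of $x_0^{a_j-1}\varphi_j$. The ring $R/x_0R$ is
a quotient of $Q$, so these classes span $R_{d-1}$ by the graded Nakayama lemma.
Hence $\nabla\omega$ is a surjection between bundles of the same rank $n$.
\end{proof}

Next we study $E$-valued forms on a general line. Near infinity put
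$s_0=y^{-d}$. The element $y\in\C^*$ carries $s\in\ell$ to
\[
y\cdot s=(1,y^{a_1}s_1,\dots,y^{a_n}s_n),
\]
which tends to $(1,0,\dots,0)\notin D$ as $y\to0$. Thus the pull-backs of $H$,
$V$, $E$ and $J$ to the $y$-line extend across $y=0$ without degenerating.

\begin{definition}
A holomorphic section $\alpha$ of $E\otimes\Omega^1$ on $\ell^\circ$ is
\emph{tame} if
\begin{enumerate}[(a)]
\item near each $c_i$, the coefficients of $\alpha/ds_0$ in a flat frame are
$O(\log|s_0-c_i|)$ on sectors, and
\item the pull-back of $\alpha$ to the $y$-line is holomorphic at $y=0$.
\end{enumerate}
We denote by $P\subset H^1(\ell^\circ,V)$ the space of classes that vanish on a
small punctured disc around each $c_i$.
\end{definition}

\begin{proposition}\label{tame}
We have $\dim P=t$, and the cohomology class defines an injection from the space
of tame forms into $P\otimes\C$.
\end{proposition}

\begin{proof}
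The group $\pi_1(\ell^\circ)$ is free on loops $\gamma_i$ around the $c_i$. A
cocycle has its class in $P$ exactly when its value at each $\gamma_i$ lies in
the line $(\gamma_i-1)V_s$. Such cocycles form a space of dimension $\mu$. The
coboundaries form a subspace of dimension $2n$, as $V_s$ has no invariants. So
$\dim P=\mu-2n=t$.

Let $\alpha$ be tame, and put $u=s_0-c_i$. By (a) we can integrate $\alpha$
along the rays from $c_i$. This gives a single valued holomorphic section $v_i$
of $V\otimes\mathcal O$ on a punctured disc, with $\nabla v_i=\alpha$ and
$v_i=O(|u|\log|u|)$. Hence the class of $\alpha$ lies in $P\otimes\C$.

Suppose this class is zero, so that $\alpha=\nabla v$ on $\ell^\circ$. Then
$v-v_i$ is flat, so $v$ is bounded near $c_i$ in flat frames. By (b), $v$ is
holomorphic at $y=0$. Apply Stokes' theorem to
\[
d\langle v,\overline\alpha\rangle=\langle\alpha\wedge\overline\alpha\rangle
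\]
on the complement of small discs around the $c_i$ and $\infty$. The boundary
terms are $O(\varepsilon\log\varepsilon)$ on $|u|=\varepsilon$ and
$O(\varepsilon)$ on $|y|=\varepsilon$. Hence
$\int_{\ell^\circ}\langle\alpha\wedge\overline\alpha\rangle=0$. Since $\alpha$
has values in $E$, the Hodge--Riemann relations force $\alpha=0$.
\end{proof}

Recall that for a smooth variety the lowest weight part $W_2H^2$ is the image of
the second cohomology of any smooth compactification \cite{D}.

\begin{proposition}\label{W2}
The space $H^1(U,V)$ is a direct summand of $H^2(J,\Q)$, the map $\partial$ is
injective, and $W_2H^2(J,\Q)=\partial T\oplus\Q(-1)$ as Hodge structures.
\end{proposition}

\begin{proof}
The eigenspaces of multiplication by $2$ on $J$ split the Leray filtration:
\[
H^2(J,\Q)=H^2(U,\Q)\oplus H^1(U,V)\oplus H^0(U,\wedge^2V).
\]
All our variations are of geometric origin. By Saito's theory \cite{Sai}, this
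is therefore a decomposition of mixed Hodge structures, and $\partial$ and the
restriction to $\ell^\circ$ are morphisms of mixed Hodge structures.

The second rational cohomology of a toric resolution of $B$ is spanned by the
exceptional divisors and the strict transform of $\Delta$. So $W_2H^2(U,\Q)=0$.
By Proposition \ref{top} (iv), $H^0(U,\wedge^2V)$ is spanned by the
polarization, and $H^0(U,H)=0$. Thus $\partial$ is injective, and its image lies
in $W_2H^1(U,V)$ because $T$ is pure of weight two.

The restriction $H^1(U,V)\to H^1(\ell^\circ,V)$ is injective, since
$\pi_1(\ell^\circ)\to\pi_1(U)$ is onto. By Zucker \cite{Z},
$W_2H^1(\ell^\circ,V)=H^1(\PP^1,j_*V)$, where $j:\ell^\circ\to\PP^1$ is the
inclusion, and this space is contained in $P$. Hence
\[
t=\dim\partial T\leqslant\dim W_2H^1(U,V)\leqslant\dim P=t. \qedhere
\]
\end{proof}

\subsection{} We now prove Theorem \ref{form}.

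\step\label{neron} We first construct $\cJ$. The monodromy around $\Delta$ is
unipotent, so the N\'eron model of $J$ over the local ring of $B$ at the generic
point of $\Delta$ is semi-abelian. Its group of components is the torsion of the
coinvariants of $\Lambda_s$ under the local monodromy. By Proposition \ref{top}
(iii) these coinvariants are $\Lambda_s/\Z\delta$, and $\delta$ is primitive. So
the special fiber is connected. Spreading the N\'eron model out and gluing it to
$J$, we obtain a quasi-projective semi-abelian scheme $\cJ\to B_1$ (see
\cite{BLR}). Here $U\subset B_1\subset A^0/\C^*$, and $B_1\cap\Delta$ is smooth
and non-empty. By Proposition \ref{top} (i) and (ii), $B\setminus B_1$ has
codimension at least two. In particular, a general line maps into $B_1$.

We extend $E$ to $B_1$ as the bundle of invariant relative one-forms of $\cJ$.
As for any semi-abelian degeneration, the periods of a local section of $E$ have
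the form $h_1+h_2\log u$, where $h_1,h_2$ are holomorphic and $u$ is a local
equation of $\Delta$.

\step By Proposition \ref{W2}, $\partial\tau$ is a class of type $(2,0)$ in
$W_2H^2(J,\C)$. It is therefore the class of a holomorphic two-form $\sigma$ on
a smooth projective compactification $\widetilde X$ of $J$. Such a form pulls
back to a regular form under any rational map from a smooth variety to
$\widetilde X$. In particular, $\sigma$ is regular on $\cJ$ and on every smooth
compactification of $\cJ$.

The class of $\sigma$ vanishes on the fibers of $J$, hence so does $\sigma$.
Contraction along the zero section thus defines
\[
\sigma'\in H^0(B_1,E\otimes\Omega^1_{B_1}).
\]
Over $U$ this is a $\nabla$-closed form, and it represents the class of $\sigma$
in $H^1(U,V)\otimes\C$, up to sign. The canonical bundle of $\cJ$ is the
pull-back of $K_{B_1}\otimes\det E$, and $\sigma^n$ is a non-zero constant
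multiple of the pull-back of $\det\sigma'$. So it remains to show that $\sigma'$
maps the tangent bundle of $B_1$ isomorphically onto $E$.

\step\label{bothtame} The restrictions of $\sigma'$ and $\nabla\omega$ to a
general line are tame. For $\sigma'$, condition (a) follows from \eqref{neron}.
The abelian scheme on the $y$-line has smooth total space near $y=0$ and maps
rationally to $\widetilde X$. So $\sigma$ is regular on it, which gives (b).

For $\nabla\omega|_\ell=\eta_0\,ds_0$, condition (b) holds because $\omega$ is
$\C^*$-invariant, hence holomorphic at $y=0$. Up to a constant, $\eta_0$ is the
$(p-1)$-st derivative in $s_0$ of the class of the Gelfand--Leray form
$dx_1\wedge\dots\wedge dx_m/dG$. At a non-degenerate critical value of a
function of $2p$ variables, the periods of that form are $h_1+u^{p-1}h_2\log u$,
with $h_1,h_2$ holomorphic in $u=s_0-c_i$ (\cite{AGV}, Part III).
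Differentiating $p-1$ times gives (a).

\step After changing the sign of $\sigma$ if necessary, $\sigma'$ and
$\nabla\omega$ have the same class in $H^1(U,V)\otimes\C$. So
$\sigma'-\nabla\omega=\nabla v$ for a holomorphic section $v$ of
$V\otimes\mathcal O_U$. On a general line $\nabla v$ is tame by
\eqref{bothtame}, and it is exact, so it vanishes by Proposition \ref{tame}.
Then $v|_{\ell^\circ}$ is a single valued flat section, hence zero. General
lines sweep out a dense set, so $v=0$ and
\[
\sigma'=\nabla\omega .
\]
By Proposition \ref{period}, $\sigma'$ is an isomorphism over $U$. We also see
that the $\eta_j$ are regular sections of $E$ on the whole of a general line.

\step Suppose that $\sigma'$ is not an isomorphism on $B_1$. As $\Delta$ is
irreducible, $\det\sigma'$ vanishes on all of $\Delta\cap B_1$. On a general
line $s_n\neq0$, so $\partial/\partial s_0,\dots,\partial/\partial s_{n-1}$ map
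to a basis of the tangent space of $B_1$ at every point. Hence for each $i$
there is a non-zero constant vector $(b_{ij})_j$ such that
$\sum_{j<n}b_{ij}\eta_j$ vanishes at $c_i$ as a section of $E$. Put
\[
\alpha_i=\sum_{j=0}^{n-1}b_{ij}\,\eta_j\,\frac{ds_0}{s_0-c_i}
\qquad(i=1,\dots,\mu).
\]
Each $\alpha_i$ is a regular section of $E\otimes\Omega^1$ on $\ell$, so it
satisfies (a). By homogeneity $\eta_j(s)=y^{a_j}\eta_j(y\cdot s)$ with
$a_j\geqslant1$, while $ds_0/(s_0-c_i)$ has a simple pole at $y=0$. So
$\alpha_i$ satisfies (b) as well.

The $\alpha_i$ are linearly independent, because $\eta_0,\dots,\eta_{n-1}$ is a
frame of $E$ on $\ell^\circ$ and the $c_i$ are distinct. Proposition \ref{tame}
now gives $\mu\leqslant t=\mu-2n$, which is absurd. This completes the proof of
Theorem \ref{form}. \qed

\section{Calculation of the invariants}

In this section we compactify $\cJ$, determine the topology of the result, and
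deduce Theorem \ref{main} and Corollary \ref{cor}.

\subsection{} We use the theorem of Sacc\`a \cite{Sac} in the following form
(\cite{LLX}, Theorem 3.1).
\begin{quote}
Let $X_0$ be a smooth quasi-projective variety with a symplectic form that
extends to a smooth compactification. Let $X_0\to B$ be a dominant morphism to a
normal projective variety, whose very general fibers are connected and
projective, and whose image has complement of codimension at least two. Then
$X_0$ is an open subset of a $\Q$-factorial terminal projective symplectic
variety, to which the form extends as a symplectic form and the morphism extends
with connected fibers.
\end{quote}
Applied to $\cJ$, it gives $\pi:X=X_f\to B$. Since $J$ is proper over $U$, we
have $\pi^{-1}(U)=J$. So $\pi$ is a Lagrangian fibration, which is Theorem
\ref{main} (i). A Lagrangian fibration of a projective symplectic variety is
equidimensional \cite{Mat,Sch}.

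\begin{claim}
$X\setminus\cJ$ has codimension at least two. In particular, $\pi^{-1}(\Delta)$
contains exactly one prime divisor.
\end{claim}

\begin{proof}
Let $\Gamma\subset X\setminus\cJ$ be a prime divisor. By equidimensionality it
dominates $\Delta$. Let $e$ be its multiplicity in $\pi^*\Delta$. Choose
coordinates $(u,u_2,\dots,u_n)$ at a general point of $\Delta=\{u=0\}$, and
consider the fiberwise volume form
\[
\theta=\sigma^n/(du\wedge du_2\wedge\dots\wedge du_n).
\]
It is a local section of $\det E$. By \eqref{neron}, the integral of
$|\theta|^2$ over a smooth fiber is bounded by a power of $\log(1/|u|)$.

At a general point of $\Gamma$, the variety $X$ is smooth and has coordinates
$(z,u_2,\dots,u_n,w_1,\dots,w_n)$ with $u=z^e$. As $\sigma^n$ does not vanish
there, $\theta$ is a unit times $z^{1-e}dw_1\wedge\dots\wedge dw_n$. So the same
integral is at least a positive multiple of $|u|^{-2(e-1)/e}$. Hence $e=1$, and
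$\pi$ is smooth at the generic point of $\Gamma$.

Now localize $B$ at the generic point of $\Delta$, and let $X^{sm}\supset\cJ$ be
the smooth locus of $\pi$. By the N\'eron mapping property, the identity of
$\cJ$ extends to a morphism $X^{sm}\to\cJ$. It preserves the symplectic form, so
it is \'etale. Being birational, it is an open immersion by Zariski's main
theorem. Thus $X^{sm}=\cJ$, which contradicts the choice of $\Gamma$.
\end{proof}

\subsection{}\label{betti} Let $\widetilde X\to X$ be a projective resolution
that is an isomorphism over the regular locus, with exceptional prime divisors
$\Gamma_i$. Since $X$ is $\Q$-factorial with rational singularities,
\[
H^2(\widetilde X,\Q)=H^2(X,\Q)\oplus\bigoplus_i\Q[\Gamma_i]
\]
(\cite{KM}, \S 12.1; see also \cite{BL}, \S 2). The restriction
$H^2(\widetilde X,\Q)\to W_2H^2(J,\Q)$ is surjective, and its kernel is spanned
by the prime divisors outside $J$. By the Claim, these are the $\Gamma_i$ and
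one divisor over $\Delta$. The class $\pi^*[\Delta]$ is non-zero, so we get an
exact sequence
\[
0\lto\Q\cdot\pi^*[\Delta]\lto H^2(X,\Q)\lto W_2H^2(J,\Q)\lto0
\]
of polarizable Hodge structures. It splits, and Proposition \ref{W2} gives
Theorem \ref{main} (ii). We also obtain $h^{2,0}(\widetilde X)=1$, so $\sigma$
spans the reflexive two-forms of $X$.

\subsection{} The zero section gives $\pi_1(J)=\Lambda_s\rtimes\pi_1(U)$, and
the open inclusions $J\subset\cJ\subset X_{reg}$ induce surjections of
fundamental groups. The preimage of $B_1$ in $A$ has complement of codimension
at least two, so $B_1$ is simply connected. As the zero section extends over
$B_1$, the factor $\pi_1(U)$ maps trivially to $\pi_1(\cJ)$. Hence $\pi_1(\cJ)$
is a quotient of the coinvariants of $\Lambda_s$, which vanish by Proposition
\ref{top} (iv). This proves Theorem \ref{main} (iii).

By the decomposition theorem (\cite{HP}, Theorem 1.5), some quasi-\'etale cover
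of $X$ is a product of an abelian variety, strict Calabi--Yau varieties of
dimension at least three, and irreducible symplectic varieties. By (iii) the
cover is $X$ itself and the abelian factor is a point. The factors have no
reflexive one-forms, so $\sigma$ is a sum of two-forms on the factors. Since
$\sigma$ is non-degenerate, there is no Calabi--Yau factor. By \S\ref{betti}
there is only one symplectic factor. Thus $X$ is irreducible symplectic.

\subsection{} To see that $X$ is singular, we adapt an argument of Koll\'ar for
the cubic, recorded in a footnote of \cite{LLX}. The chart $B_0=\{s_0\neq0\}$ of
$B$ is the quotient of $A'=\{s_0=1\}\cong\C^n$ by a diagonal action of $\Z/d$.
By Proposition \ref{top} (i), the action is free in codimension one. Let $X'$ be
the normalization of $\pi^{-1}(B_0)$ in the function field of $J\times_BA'$.
Since $\pi$ is equidimensional, the $\Z/d$-cover $X'\to\pi^{-1}(B_0)$ is \'etale
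in codimension one. If $X$ were smooth, the cover would be \'etale by purity of
the branch locus, and $\Z/d$ would act freely on $X'$.

On the other hand, the zero section is an equivariant rational section of the
proper morphism $X'\to A'$. The lexicographic monomial valuation of $\C(A')$
centered at the origin is invariant and has residue field $\C$. Its center on
the closure of the section is a fixed point of $X'$. Therefore $X$ is singular.
A projective crepant resolution of a $\Q$-factorial terminal variety is an
isomorphism, so (iv) follows. This completes the proof of Theorem \ref{main}.
\qed

\subsection{} Finally, let $(q_1,\dots,q_4)$ be one of Reid's 95 weight systems
(\cite{IF}, \S 13.3), in increasing order, and let $g$ be a general polynomial
of degree $d=\sum q_i$. Either all $q_i<d/2$, and $f=g$ is of K3 type; or
$q_4=d/2$, and completing the square gives $g=f+x_4^2$ with $f$ of K3 type. Let
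$r$ be the number of exceptional curves in the minimal resolution of the K3
surface $Z$. Then $t=21-r$, and Theorem \ref{main} reads
\[
b_2(X_f)=23-r,\qquad
\dim X_f=\prod_{i=1}^4\Big(\frac d{q_i}-1\Big)-21+r .
\]
The singularities of $Z$ are listed in \emph{loc.\ cit.} For instance,
$f=x_1^{42}+x_2^7+x_3^3$ belongs to $(1,6,14,21)$. Here $\mu=492$, and $Z$ has
singularities $A_1$, $A_2$, $A_6$, so $r=9$, $b_2=14$ and $\dim X_f=480$. The
table gives the result for every weight system, with $\dim X_f$ as a subscript.

{\small
\renewcommand{\arraystretch}{1.25}
\begin{longtable}{c||>{\raggedright\arraybackslash}p{0.85\textwidth}}
$b_2$ & $(q_1,q_2,q_3,q_4)_{\dim X_f}$\\ \hline
\endhead
5 & $(7,8,9,12)_{84}$, $(5,6,8,11)_{92}$, $(7,8,10,25)_{126}$\\
6 & $(5,6,7,9)_{84}$, $(4,5,7,9)_{92}$, $(4,6,7,11)_{98}$, $(5,6,8,19)_{128}$,
$(5,7,8,20)_{128}$, $(3,5,11,14)_{148}$, $(4,5,13,22)_{182}$,
$(5,6,22,33)_{240}$\\
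7 & $(4,5,6,9)_{90}$, $(3,4,7,10)_{114}$, $(4,5,7,16)_{130}$,
$(4,6,7,17)_{130}$, $(3,4,10,13)_{148}$, $(3,5,11,19)_{184}$,
$(4,5,18,27)_{240}$\\
8 & $(3,4,5,7)_{90}$, $(3,5,6,7)_{90}$, $(3,4,5,8)_{96}$, $(3,6,7,8)_{96}$,
$(4,5,6,15)_{124}$, $(3,4,7,14)_{144}$, $(2,5,9,11)_{154}$,
$(3,4,10,17)_{180}$, $(3,4,11,18)_{194}$, $(3,5,16,24)_{252}$\\
9 & $(3,4,5,6)_{84}$, $(2,5,6,7)_{110}$, $(3,4,5,12)_{126}$,
$(2,5,9,16)_{200}$, $(3,4,14,21)_{240}$\\
10 & $(3,3,4,5)_{80}$, $(2,3,5,5)_{96}$, $(2,3,5,7)_{112}$, $(2,3,5,8)_{122}$,
$(2,4,5,9)_{124}$, $(2,3,7,9)_{144}$, $(2,5,6,13)_{160}$, $(2,3,8,11)_{174}$,
$(2,6,7,15)_{176}$, $(2,5,14,21)_{288}$\\
11 & $(2,3,4,5)_{90}$, $(2,3,4,7)_{108}$, $(2,3,5,10)_{144}$,
$(2,4,5,11)_{144}$, $(2,3,7,12)_{178}$, $(2,3,8,13)_{198}$\\
12 & $(2,3,3,4)_{80}$, $(2,3,4,9)_{130}$, $(1,5,7,8)_{198}$,
$(1,6,8,9)_{220}$, $(2,3,10,15)_{242}$\\
13 & $(2,2,3,5)_{94}$, $(1,4,5,6)_{154}$, $(1,4,6,7)_{176}$,
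$(1,5,7,13)_{274}$, $(1,6,8,15)_{308}$\\
14 & $(1,3,4,4)_{120}$, $(2,2,3,7)_{120}$, $(1,3,4,5)_{132}$,
$(1,3,5,6)_{156}$, $(1,3,4,7)_{164}$, $(1,4,5,10)_{216}$, $(1,4,6,11)_{240}$,
$(1,3,7,10)_{252}$, $(1,4,9,14)_{330}$, $(1,5,12,18)_{422}$,
$(1,6,14,21)_{480}$\\
15 & $(1,3,4,8)_{182}$, $(1,3,5,9)_{208}$, $(1,3,7,11)_{272}$,
$(1,4,10,15)_{364}$\\
16 & $(1,2,3,3)_{98}$, $(1,2,3,4)_{112}$, $(1,2,3,5)_{130}$,
$(1,2,4,5)_{140}$, $(1,2,5,7)_{194}$, $(1,3,8,12)_{308}$\\
17 & $(1,2,2,3)_{90}$, $(1,2,3,6)_{150}$, $(1,2,4,7)_{180}$,
$(1,2,5,8)_{216}$\\
18 & $(1,2,2,5)_{128}$, $(1,2,6,9)_{256}$\\
20 & $(1,1,2,2)_{82}$, $(1,1,2,3)_{102}$, $(1,1,3,4)_{142}$\\
21 & $(1,1,2,4)_{128}$, $(1,1,3,5)_{170}$\\
22 & $(1,1,1,2)_{76}$, $(1,1,4,6)_{222}$\\
23 & $(1,1,1,1)_{60}$, $(1,1,1,3)_{104}$
\end{longtable}}

Six pairs $(\dim,b_2)$ occur twice, namely $(128,6)$, $(130,7)$, $(90,8)$,
$(96,8)$, $(144,11)$ and $(120,14)$, and the others occur once. This leaves 89
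values. Both numbers are invariant under locally trivial deformation \cite{BL},
so Corollary \ref{cor} follows. \qed

\begin{remark}
Reid's list does not exhaust the singularities of K3 type. For example,
$f=x_1^6+x_2^3+x_3^3+x_4^3+x_5^3$ has $\mu=80$ and $\dim Q_d=14$. It gives a
variety of dimension 64 with $b_2=18$, which is not in the table. The total
number of weight systems of K3 type is finite \cite{KS}.
\end{remark}

\end{document}
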